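\documentclass[11pt,leqno]{article}
\usepackage{amsthm,amsfonts,amssymb,amsmath}
\usepackage{fullpage}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\hg}{\hat g}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Sc}{Scal}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Nonlocalized Stability of Ricci-Flat Products under the Ricci Flow}
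\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Ricci flow near products $\R^k\times F$, where $F$ is a closed, simply connected Ricci-flat manifold that is linearly stable and integrable, for example a K3 surface or a Calabi--Yau or $G_2$ manifold. Each closed quotient of such a product is known to be dynamically stable, but the proofs rest on a spectral gap that closes along finite covers. We prove that $\R^k\times F$ is stable under all perturbations that are small in $L^\infty$, with no decay at infinity. The Ricci curvature decays like $t^{-1}$, and the solution approaches a slowly modulated family of Ricci-flat products. This extends the theorem of Koch and Lamm for Euclidean space to non-flat backgrounds, and gives one radius of stability for all quotients at once. We deduce a Liouville theorem for Ricci-flat metrics on $\R^k\times F$ that needs no K\"ahler hypothesis, and a sharp local bound on scalar curvature.
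\end{abstract}

\section{Introduction}\label{S:intro}

This paper concerns the long-time behavior of the Ricci flow
\begin{equation}\label{e:rf}
\p_tg=-2\Ric(g)
\end{equation}
near its equilibria, the Ricci-flat metrics. On closed manifolds their stability is well understood \cite{GIK,Has,HM,Ses}. On noncompact manifolds the problem, raised for instance in \cite{HHS}, has been studied mainly for \emph{localized} perturbations, which lie in a weighted space or in some $L^p$ with $p<\infty$. See \cite{SSS} for Euclidean space, \cite{DK,DO,KP,SW} for ALE spaces and \cite{KO} for ALF spaces. For \emph{nonlocalized} perturbations, which are merely bounded, Koch and Lamm \cite{KL} proved that flat $\R^n$ is stable. We know of no such result for a noncompact Ricci-flat manifold that is not flat.

We address this problem for the Ricci-flat manifolds that cover closed ones. By the splitting theorem \cite{CG}, the universal cover of a closed Ricci-flat manifold is a product
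\begin{equation}\label{e:product}
M=\R^k\times F,\qquad \hg=g_{\R^k}+g_F,
\end{equation}
with $(F,g_F)$ closed, simply connected and Ricci-flat. We assume that $k\geq1$ and that $F$ is not a point. As usual, we replace \eqref{e:rf} by the Ricci--DeTurck flow
\begin{equation}\label{e:rdt}
\p_tg=-2\Ric(g)+\mathcal{L}_Wg,\qquad W^c=g^{ab}\left(\Gamma^c_{ab}(g)-\Gamma^c_{ab}(\hg)\right),
\end{equation}
whose solutions pull back to solutions of \eqref{e:rf} under the flow of $-W$. The linearization of \eqref{e:rdt} about $\hg$ is $\p_th=\Delta_Lh$, where $\Delta_L$ is the Lichnerowicz Laplacian. Our only hypothesis concerns the corresponding operator $\Delta_L^F$ on the compact factor.

\begin{definition}\label{D:stable}
A closed, simply connected Ricci-flat manifold $(F,g_F)$ is \emph{normally stable} if:
\begin{itemize}
\item[(i)] it is linearly stable, that is, $-\Delta_L^F\geq0$ on symmetric $2$-tensors;
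\item[(ii)] it is integrable, that is, there are Ricci-flat metrics $g_a=g_F+a+O(|a|^2)$ on $F$ depending smoothly on $a$ in a neighborhood of $0$ in $K_F:=\ker\Delta_L^F$.
\end{itemize}
\end{definition}

\begin{remark}
Both conditions hold whenever $F$ carries a nonzero parallel spinor: see \cite{DWW,Wang} for (i) and \cite{AKWW} for (ii). This covers the holonomy groups $SU(m)$, $Sp(m)$, $G_2$, $Spin(7)$ and their products. To our knowledge, it covers the compact factor of every known closed Ricci-flat manifold.
\end{remark}

For one fixed closed quotient of \eqref{e:product}, these facts combine with the results of \v{S}e\v{s}um \cite{Ses} and Haslhofer \cite{Has} to give the following.

\begin{proposition}\label{P:closed}
Let $(X,\hg)$ be a closed manifold whose universal cover carries a nonzero parallel spinor. Then $\hg$ has a neighborhood in the space of smooth metrics on $X$ from which the Ricci flow exists for all time and converges exponentially, modulo diffeomorphisms, to a Ricci-flat metric.
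\end{proposition}

The neighborhood produced by these arguments depends on the first positive eigenvalue of $-\Delta_L$ on $X$. On $X=(\R^k/N\mathbb{Z}^k)\times F$ this eigenvalue is at most $4\pi^2/N^2$. Proposition \ref{P:closed} therefore leaves open whether the basin of attraction shrinks as $N\to\infty$, and it says nothing about $M$ itself. Our main result settles both points. To state it, we note that the translation invariant equilibria of \eqref{e:rdt} near $\hg$ form a family of Ricci-flat products $\hg_p$, where $p$ ranges over a neighborhood of $0$ in $K:=\Sym^2\R^k\oplus K_F$; see Lemma \ref{L:equilibria}.

\begin{theorem}[Uniform Nonlocalized Stability]\label{T:main}
Let $(F,g_F)$ be normally stable and let $k\geq1$. There are positive constants $\eps,C,C_0,C_1,\dots$, depending only on $k$ and $(F,g_F)$, with the following property. Let $(X,\hg)$ be any complete manifold with universal cover \eqref{e:product}, and let $g_0$ be a continuous metric on $X$ with
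\[
E_0:=\|g_0-\hg\|_{L^\infty(X)}<\eps.
\]
Then \eqref{e:rdt} has a continuous solution on $X\times[0,\infty)$ with $g(0)=g_0$, smooth for $t>0$, such that
\begin{equation}\label{e:main1}
\|g(t)-\hg\|_{L^\infty(X)}+t\,\|\Ric(g(t))\|_{L^\infty(X)}\leq CE_0\qquad\text{for all }t>0.
\end{equation}
Moreover, there is a smooth modulation function $p:\R^k\times[1,\infty)\to K$ with
\begin{equation}\label{e:main2}
|p|+t^{1/2}|\p_xp|+t\left(|\p_x^2p|+|\p_tp|\right)\leq CE_0
\end{equation}
such that the lift of $g$ to $M$ satisfies, for all $x\in\R^k$, $t\geq1$ and $j\geq0$,
\begin{equation}\label{e:main3}
\left\|g(t)-\hg_{p(x,t)}\right\|_{C^j(B_1(x)\times F)}\leq C_jE_0\,t^{-1/2}.
\end{equation}
\end{theorem}

The obstacle to such a result is the moduli space of Ricci-flat metrics. In the ALE setting, Kr\"oncke and Petersen \cite{KP} treat perturbations in $L^q\cap L^\infty$ for $q$ less than the dimension, and they explain that beyond this range their bound on the drift along the moduli is not integrable in time. In our setting the linear flow gives no decay at all for $p$, and only $t^{-1/2}$ for $\p_xp$ and for the component $w$ transverse to the equilibria. The equation for $p$ could contain terms of the form $p\,\p_xp$ and $p\,w$, and these would destroy any estimate in $L^\infty$.

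The key step of the proof is to show that neither term is really present. The first vanishes because the reflection $x\mapsto-x$ fixes every $\hg_p$. The second is removed by projecting along the range of the linearization at $\hg_p$ instead of the one at $\hg$. In the resulting variable $u$, a function on $\R^k$ with values in a Sobolev space over $F$, the flow reads
\[
(\p_t+\cD^*\cD)u=\cD^*O\left(|u||\cD u|+|\cD u|^2\right)+O\left(|\cD u|^2\right),
\]
where $\cD u$ consists of $\p_xu$ and the transverse part of $u$. This is the structure that the Ricci--DeTurck flow has on flat space. The last term is still critical, since $t^{-1}$ is not integrable, and we control it by a localized energy estimate.

\begin{remark}
Several ingredients come from earlier work. Measuring critical gradient terms in a Carleson-type norm is the method of Koch and Lamm \cite{KL}. Bamler \cite{Ba14} combined it with a splitting into neutral and damped components on hyperbolic cusps, whose cross sections are flat. Projections that move with the reference metric appear in \cite{KP}. Spatially dependent modulations are standard for periodic waves \cite{JZ}. Johnson and Perkins \cite{JP} used them to obtain estimates uniform in the period, and they have been applied to bounded perturbations of waves and fronts in \cite{dR,dRvW}. There the modulation is a scalar, so that the Cole--Hopf transform is available. Ours is vector valued.
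\end{remark}

Theorem \ref{T:main} does not assert that $g(t)$ converges, and even bounded solutions of the heat equation need not do so. Convergence holds in the following two cases. The first gives Proposition \ref{P:closed} with a $C^0$ ball whose radius depends only on the universal cover.

\begin{corollary}\label{C:conv}
In the setting of Theorem \ref{T:main}, the following hold.
\begin{itemize}
\item[(i)] If $X$ is closed, then $g(t)$ converges exponentially in every $C^j$ to a Ricci-flat metric.
\item[(ii)] If $X=M$ and $|g_0-\hg|\to0$ as $|x|\to\infty$, at any rate, then $\|g(t)-\hg\|_{C^j(M)}\to0$ for every $j$.
\end{itemize}
\end{corollary}

Our remaining results do not mention the flow. Hein \cite{Hein} proved that a Ricci-flat K\"ahler metric on $\mathbb{C}^m\times F$, with $F$ Calabi--Yau, is a product up to an automorphism if it is uniformly equivalent to one. We require the constant of equivalence to be close to $1$, but need no complex structure.

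\begin{corollary}\label{C:liouville}
Let $F$ and $\eps$ be as in Theorem \ref{T:main}. Every smooth Ricci-flat metric $g_0$ on $M$ with $\|g_0-\hg\|_{L^\infty}<\eps$ is isometric to one of the products $\hg_p$.
\end{corollary}

Finally, Gromov asked how much the infimum of the scalar curvature can increase under a perturbation of size $E_0$ in $C^0$. On a general background the sharp answer is of order $E_0^{1/2}$, on balls no larger than the curvature scale \cite{Lee,MY}. On our backgrounds the dependence is linear, at all scales.

\begin{corollary}\label{C:scal}
Let $F$ and $\eps$ be as in Theorem \ref{T:main}. There is a constant $C$ such that, for every $R>0$, every smooth metric $g_0$ on $B_R\times F$ with $E_0=\sup|g_0-\hg|<\eps$ satisfies
\[
\inf_{B_R\times F}\Sc(g_0)\leq CE_0R^{-2}.
\]
\end{corollary}

The metrics $\left(1+\delta(1-|x|^2/R^2)\right)^{4/(n-2)}\hg$, with $n=\dim M$ and $\delta>0$ small, show that this bound is sharp in both $E_0$ and $R$.

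\medskip

The paper is organized in three further sections. Section \ref{S:prelim} recalls the short-time theory and constructs the equilibria $\hg_p$. Section \ref{S:linear} proves linear estimates that hold uniformly at all large scales. In Section \ref{S:decomp} we introduce the variable $u$ and derive its equation, and in Section \ref{S:iteration} we close a nonlinear iteration. Section \ref{S:decay} completes the proof of Theorem \ref{T:main}, and Section \ref{S:cor} proves the corollaries. A bound on singular integrals is deferred to an Appendix.

\section{Preliminaries}\label{S:prelim}

Throughout, $\nabla$ and pointwise norms refer to $\hg$, and we write $h=g-\hg$. Greek indices refer to $\R^k$, the index $i$ to $F$, and $a,b,c$ to all directions. Repeated indices are summed. The symbol $\lesssim$ hides a constant that depends only on $k$, $(F,g_F)$ and the number of derivatives involved. Solutions on $X$ are always lifted to $M$ before being estimated.

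\subsection{Short-Time Theory}

Since $\hg$ is Ricci-flat, \cite[Lemma 2.1]{Shi} shows that \eqref{e:rdt} takes the form
\begin{equation}\label{e:h}
\p_th=\Delta_Lh+\nabla_a\left((g^{ab}-\hg^{ab})\nabla_bh\right)+Q(h,\nabla h).
\end{equation}
Here $Q$ is a sum of contractions of $g^{-1}$, $\hg^{-1}$, $h$, $\nabla h$ and $\Rm(\hg)$, and $|Q|\lesssim|h|^2+|\nabla h|^2$ for small $h$. We set
\[
\Box:=\p_t-g^{ab}\nabla_a\nabla_b.
\]
On functions, $\Box=\p_t-\Delta_g-W$, so $\Box$ is the heat operator of the associated Ricci flow. We call $g$ a \emph{small solution} on $[0,T]$ if it is continuous, solves \eqref{e:rdt} smoothly for $t>0$, and satisfies $|h|\leq\delta_1$, where $\delta_1$ is the constant in the next lemma.

\begin{lemma}\label{L:short}
There are constants $0<\delta_2<\delta_1$, independent of $X$, such that the following hold.
\begin{itemize}
\item[(i)] Every continuous metric $g_0$ on $X$ with $|g_0-\hg|\leq\delta_2$ is the initial value of a small solution on $[0,1]$, which is smooth up to $t=0$ if $g_0$ is smooth.
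\item[(ii)] Every small solution on $[0,T]$ satisfies, for $0\leq t_0<t\leq\min(T,t_0+4)$ and $j,l\geq0$,
\[
\|\nabla^j\p_t^lh(t)\|_{L^\infty}\lesssim(t-t_0)^{-j/2-l}\|h(t_0)\|_{L^\infty}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
Simon \cite{Sim}, building on \cite{Shi}, proved existence on a time interval depending only on the dimension and the curvature of $\hg$, together with the bounds in (ii) without the factor $\|h(t_0)\|_{L^\infty}$. For $\delta_1$ small, \eqref{e:h} gives
\begin{equation}\label{e:sub}
\Box|h|^2\leq C|h|^2.
\end{equation}
The maximum principle applies to bounded subsolutions on $M$ because $\Box(|x|^2+Ct)\geq0$. Hence $\|h(t)\|_{L^\infty}\leq e^{C(t-t_0)}\|h(t_0)\|_{L^\infty}$, and the existence result can be iterated up to time $1$. Finally, \eqref{e:h} can be read as a linear system for $h$ with principal part $\Box$, whose coefficients obey scale invariant bounds by Simon's estimates. Interior Schauder estimates then give (ii).
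\end{proof}

\subsection{Spectral Properties \& the Family of Equilibria}

We regard a symmetric $2$-tensor on $M$ as a function of $x\in\R^k$ whose values are sections of the bundle
\begin{equation}\label{e:bundle}
\Sym^2\R^k\oplus\left(\R^k\otimes T^*F\right)\oplus\Sym^2T^*F
\end{equation}
over $F$. Then $\Delta_L=\Delta_x-A$, where $A$ acts as $\nabla^*\nabla$ on the first two summands and as $-\Delta_L^F$ on the third. Thus $A$ is elliptic, self-adjoint and nonnegative. Since $F$ is closed and simply connected, it has no nonzero parallel $1$-form, and so $\ker A=K$.

Let $\Pi$ be the $L^2(F)$-orthogonal projection onto $K$. For $r>0$ we give the Sobolev space $H^r$ of sections of \eqref{e:bundle} the equivalent Hilbert norm
\[
\|f\|_{H^r}^2=\|\Pi f\|_{L^2}^2+\|A^{r/2}f\|_{L^2}^2,
\]
and we put $H^r_\perp=H^r\cap\ker\Pi$. We fix an integer $s>2+\frac12\dim F$. Norms and inner products without a subscript are those of $H^s$ or of its Cartesian powers.

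Separating the derivatives along $\R^k$ in \eqref{e:h}, we obtain
\begin{equation}\label{e:split}
(\p_t-\Delta_x)h=\cN^0(h,z)+\p_\alpha\cN^\alpha(h,z),\qquad z=(z_1,\dots,z_k)=\p_xh,
\end{equation}
where
\[
\cN^\alpha=(g^{\alpha b}-\hg^{\alpha b})\nabla_bh,\qquad
\cN^0=-Ah+\nabla_i\left((g^{ib}-\hg^{ib})\nabla_bh\right)+Q(h,\nabla h).
\]
We treat $(h,z)\in H^{s+1}\times(H^s)^k$ as independent variables. As $H^{s-1}$ and $H^s$ are algebras, $\cN^0$ and $\cN^\alpha$ are real analytic near the origin, with values in $H^{s-1}$ and $H^s$ respectively. Both $\cN^0+Ah$ and $\cN^\alpha$ vanish to second order at the origin.

Let $J$ be the involution of \eqref{e:bundle} that changes the sign of the middle summand. It commutes with $A$ and is the identity on $K$. The reflection $x\mapsto-x$ is an isometry of $\hg$ that preserves the product structure, and it pulls $h(x)$ back to $Jh(-x)$. Therefore
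\begin{equation}\label{e:reflect}
\cN^0(Jh,-Jz)=J\cN^0(h,z).
\end{equation}

\begin{lemma}[Equilibria]\label{L:equilibria}
There is a real analytic map $\Psi$ from a neighborhood of $0$ in $K$ to $H^{s+1}$, with $\Pi\Psi(p)=p$ and $\Psi(p)=p+O(|p|^2)$, such that $\hg_p:=\hg+\Psi(p)$ is the product of a constant metric on $\R^k$ and a smooth Ricci-flat metric $\gamma_p$ on $F$, and $W(\hg_p)=0$. In particular,
\begin{equation}\label{e:equil}
J\Psi(p)=\Psi(p),\qquad \cN^0(\Psi(p),0)=0,\qquad\cN^\alpha(\Psi(p),0)=0.
\end{equation}
\end{lemma}

\begin{proof}
The operator $A:H^{s+1}_\perp\to H^{s-1}_\perp$ is invertible. By the analytic implicit function theorem, the small solutions of $(1-\Pi)\cN^0(h,0)=0$ form a graph $h=\Psi(p)$ over $K$, with $\Psi(p)=p+O(|p|^2)$.

If $a\in K_F$, then $\tr a$ is harmonic and $\dv a$ lies in the kernel of $\nabla^*\nabla$. Hence $\dv a-\frac12d\tr a=0$. Consider the tension field of a map $\phi:(F,g_a)\to(F,g_F)$ near $(\phi,a)=(\mathrm{id},0)$. Its derivative in $\phi$ is the Laplacian on vector fields, which is invertible. Its derivative in $a$ is $-(\dv a-\frac12d\tr a)^\sharp=0$. The implicit function theorem, in H\"older spaces of high order, gives harmonic diffeomorphisms $\phi_a=\mathrm{id}+O(|a|^2)$. The smooth Ricci-flat metrics
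\[
\tilde g_a=(\phi_a)_*g_a=g_F+a+O(|a|^2)
\]
form a $C^1$ family in $H^{s+1}$, and their DeTurck fields vanish.

For small $b\in\Sym^2\R^k$, the product $(g_{\R^k}+b)+\tilde g_a$ is thus an equilibrium of \eqref{e:rdt} with $W=0$. So $b+\tilde g_a-g_F$ lies on the graph of $\Psi$. The map $(b,a)\mapsto\Pi(b+\tilde g_a-g_F)$ has derivative the identity at $0$, so these products fill the graph near $0$. The last identity in \eqref{e:equil} holds because $g^{\alpha i}=0$ for a product.
\end{proof}

By Lemma \ref{L:short}(ii), applied to the equilibrium $\hg_p$, all derivatives of $\Psi(p)$ are $O(|p|)$.

\section{Uniform Linear Estimates}\label{S:linear}

The linear flow damps $H^s_\perp$ exponentially and acts on $K$ by the heat equation. To treat the two parts together, we define
\[
\cD v=\left(A^{1/2}v,\p_1v,\dots,\p_kv\right),\qquad
\cD^*f=A^{1/2}f_0-\p_\alpha f_\alpha,
\]
so that $\cD^*\cD=-\Delta_L$. The semigroup $S(\sigma)=e^{\sigma\Delta_L}$ is convolution in $x$ with $G_\sigma(x)e^{-\sigma A}$, where $G_\sigma$ is the heat kernel of $\R^k$. The spectral theorem gives $\|A^re^{-\sigma A}\|\leq C_r\sigma^{-r}$ on $H^s$. Hence the kernels $\cK(x,\sigma)$ of
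\begin{equation}\label{e:four}
S(\sigma),\qquad\cD S(\sigma),\qquad S(\sigma)\cD^*,\qquad\cD S(\sigma)\cD^*
\end{equation}
satisfy, in operator norm and with $m=0,1,1,2$ respectively,
\begin{equation}\label{e:kernel}
\|\cK\|+\sigma^{1/2}\|\p_x\cK\|+\sigma\|\p_\sigma\cK\|\lesssim\sigma^{-(k+m)/2}e^{-|x|^2/8\sigma}.
\end{equation}
In other words, $A^{1/2}$ costs no more than a derivative in $x$.

For a function $f$ on $\R^k\times I$ with values in a Banach space, let $[f]_I$ be its H\"older seminorm of exponent $\frac12$ for the parabolic distance $|x-x'|+|t-t'|^{1/2}$. Given $T\geq1$, we put $I_t=[\max(1,t/2),t]$ and
\[
\|f\|_{L^\infty_\beta}=\sup_{x,\;1\leq t\leq T}t^\beta\|f(x,t)\|,\qquad
\|f\|_{C_\beta}=\|f\|_{L^\infty_\beta}+\sup_{1\leq t\leq T}t^{\beta+1/4}[f]_{I_t}.
\]
These norms satisfy $\|f_1f_2\|_{C_{\beta_1+\beta_2}}\lesssim\|f_1\|_{C_{\beta_1}}\|f_2\|_{C_{\beta_2}}$ for bounded bilinear products. We write $\mu(v)$ for $\|v\|_{C_0}+\|\cD v\|_{C_0}$, computed with $\min(T,4)$ in place of $T$. Finally, we use the weights
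\[
\eta_{x_0,t}(x)=e^{-|x-x_0|/\sqrt t}.
\]

\begin{proposition}[Linear Estimates]\label{P:linear}
Let $v$, $f$, $e$ be smooth functions on $\R^k\times[1,T]$ with values in $H^{s+1}$, $(H^s)^{k+1}$, $H^s$, bounded with all their derivatives, such that
\[
(\p_t+\cD^*\cD)v=\cD^*f+e.
\]
Then, for $\beta\in\{0,\frac12\}$ and with constants independent of $T$,
\begin{equation}\label{e:schauder}
\|v\|_{C_\beta}+\|\cD v\|_{C_{\beta+1/2}}\lesssim\mu(v)+\|v\|_{L^\infty_\beta}+\|f\|_{C_{\beta+1/2}}+\|e\|_{L^\infty_{\beta+1}}
\end{equation}
and
\begin{equation}\label{e:sup}
\|v\|_{L^\infty_0}\lesssim\mu(v)+\|f\|_{L^\infty_{1/2}}+\|e\|_{L^\infty_1}+\sup_{x_0,\;1\leq t\leq T}t^{-k/2}\int_1^t\!\!\int_{\R^k}\eta_{x_0,t}\|e\|\,dx\,d\tau.
\end{equation}
\end{proposition}

\begin{proof}
In \eqref{e:schauder}, the times $t\leq4$ are controlled by $\mu(v)$. For $4\leq t\leq T$, let $\chi(\tau)$ be a smooth cutoff that vanishes for $\tau\leq t/4$, equals $1$ for $\tau\geq t/2$, and has $|\chi'|\lesssim t^{-1}$. Duhamel's formula gives
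\[
\chi v=(S\cD^*)*(\chi f)+S*(\chi e+\chi'v),
\]
where $*$ denotes space-time convolution. We apply Lemma \ref{L:singular} with $R=\sqrt t$ to this formula and to its image under $\cD$. With $N_I(f)=\sup_{\R^k\times I}\|f\|+t^{1/4}[f]_I$ and $I'=[t/4,t]$, this yields
\[
N_{I_t}(v)+t^{1/2}N_{I_t}(\cD v)\lesssim t^{1/2}N_{I'}(f)+\sup_{\R^k\times I'}\left(t\|e\|+\|v\|\right).
\]
Since $I'=I_{t/2}\cup I_t$, multiplying by $t^\beta$ and taking the supremum proves \eqref{e:schauder}.

For \eqref{e:sup}, we write
\[
v(t)=S(t-1)v(1)+\int_1^tS(t-\tau)\left(\cD^*f(\tau)+e(\tau)\right)d\tau
\]
and evaluate at $x_0$. The first term is at most $\mu(v)$. By \eqref{e:kernel}, the contribution of $f$ is bounded by a multiple of
\[
\|f\|_{L^\infty_{1/2}}\int_0^t(t-\tau)^{-1/2}\tau^{-1/2}\,d\tau=\pi\|f\|_{L^\infty_{1/2}}.
\]
The contribution of $e$ from $\tau\geq t/2$ is at most $\|e\|_{L^\infty_1}$. For $\tau\leq t/2$ we have $G_{t-\tau}(x_0-x)\lesssim t^{-k/2}\eta_{x_0,t}(x)$, which gives the last term in \eqref{e:sup}.
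\end{proof}

\section{Uniform Nonlinear Stability}\label{S:nonlinear}

Let $g$ be a small solution on $[0,T]$, with $T\geq1$, such that
\begin{equation}\label{e:apriori}
|h|\leq\delta_0\quad\text{on }M\times[0,T].
\end{equation}
Here $\delta_0\leq\delta_1$ is a small constant depending only on $k$ and $(F,g_F)$. By Lemma \ref{L:short}(ii), every derivative of $h$ is $O(\delta_0)$ for $t\geq1$. Thus $(h,\p_xh)$ stays in a small ball of $H^{s+1}\times(H^s)^k$, on which the analytic maps below are defined and have bounded derivatives of each order.

\subsection{Nonlinear Decomposition and the Reduced Equation}\label{S:decomp}

We decompose the perturbation on each fiber as
\begin{equation}\label{e:decomp}
h=\Psi(p)+w,\qquad p=\Pi h,\qquad\Pi w=0,
\end{equation}
and introduce the linearizations
\[
L(p)=D_h\cN^0(\Psi(p),0),\qquad B^\alpha(p)=D_{z_\alpha}\cN^0(\Psi(p),0).
\]
We have $L(0)=-A$ and $B^\alpha(0)=0$. Differentiating \eqref{e:reflect} at $(\Psi(p),0)$ shows that
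\begin{equation}\label{e:parity}
L(p)J=JL(p),\qquad B^\alpha(p)J=-JB^\alpha(p).
\end{equation}

The linear map $(a,v)\mapsto D\Psi(p)a+L(p)v$ from $K\times H^{s+1}_\perp$ to $H^{s-1}$ equals $a-Av$ at $p=0$, so it is invertible for small $p$. Let $P(p):H^{s-1}\to K$ be the first component of its inverse. It is analytic in $p$ and satisfies
\begin{equation}\label{e:P}
P(0)=\Pi,\qquad P(p)D\Psi(p)=\mathrm{id}_K,\qquad P(p)L(p)=0\ \text{ on }H^{s+1}_\perp.
\end{equation}
The involution $J$ sends $D\Psi(p)a+L(p)v$ to $D\Psi(p)a+L(p)Jv$, and hence $P(p)J=P(p)$. Using this together with $JD\Psi=D\Psi$ and \eqref{e:parity}, we find
\[
PB^\alpha D\Psi=PB^\alpha JD\Psi=-PJB^\alpha D\Psi=-PB^\alpha D\Psi.
\]
This gives the cancellation on which the proof depends:
\begin{equation}\label{e:cancel}
P(p)B^\alpha(p)D\Psi(p)=0.
\end{equation}

We now define the new unknown
\[
u=\Theta(h):=q+w,\qquad q:=p+P(p)w\in K.
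\]
For $r=s-1,s,s+1$, the map $\Theta$ is analytic near $0$ in $H^r$, with $\Theta(0)=0$ and $D\Theta(0)=\mathrm{id}$. Moreover $\Theta(\Psi(p))=p$, and \eqref{e:P} gives
\begin{equation}\label{e:DTheta}
\Pi D\Theta(\Psi(p))v=\Pi v+P(p)\left(v-D\Psi(p)\Pi v\right)=P(p)v.
\end{equation}
By the inverse function theorem,
\[
(h,z)\longmapsto Y=(q,V),\qquad V=\left(A^{1/2}w,\,D\Theta(h)z_1,\dots,D\Theta(h)z_k\right),
\]
is an analytic diffeomorphism between neighborhoods of the origin in $H^{s+1}\times(H^s)^k$ and in $K\times H^s_\perp\times(H^s)^k$. It carries the set $\{w=0,\ z=0\}$ to $\{V=0\}$. Along the solution, $Y=(\Pi u,\cD u)$.

We say that an analytic function of $Y$, or equivalently of $(h,z)$, is of class $\cO_1$ if it vanishes on $\{V=0\}$ and its derivative vanishes at the origin. We say that it is of class $\cO_2$ if it vanishes to second order along $\{V=0\}$. Such functions are bounded by multiples of $\|Y\|\|V\|$ and $\|V\|^2$ respectively.

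\begin{lemma}\label{L:reduced}
There are maps $\cR$ of class $\cO_1$, with values in $(H^s)^{k+1}$, and $\cQ$ of class $\cO_2$, with values in $H^s$, such that
\begin{equation}\label{e:u}
(\p_t+\cD^*\cD)u=\cD^*\cR(Y)+\cQ(Y)\qquad\text{on }\R^k\times[1,T].
\end{equation}
\end{lemma}

\begin{proof}
Since $Au=Aw$, the chain rule and \eqref{e:split} give
\begin{equation}\label{e:chain}
(\p_t-\Delta_x+A)u=\p_\alpha\left(D\Theta(h)\cN^\alpha\right)+Z-D^2\Theta(h)\left[z_\alpha,z_\alpha+\cN^\alpha\right],
\end{equation}
where $Z=D\Theta(h)\cN^0+Aw$. By \eqref{e:equil}, the term $D\Theta(h)\cN^\alpha$ is of class $\cO_1$ and the last term of \eqref{e:chain} is of class $\cO_2$, both with values in $H^s$. Also $Z$ is of class $\cO_1$ with values in $H^{s-1}$, because $\cN^0$ and $-Aw$ both have linear part $-Ah$ at the origin.

It remains to treat $\Pi Z=\Pi D\Theta(h)\cN^0$. We expand in $(w,z)$ at fixed $p$. By \eqref{e:equil}, \eqref{e:DTheta} and \eqref{e:P},
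\[
\Pi Z=P(p)\left(L(p)w+B^\alpha(p)z_\alpha\right)+\cO_2=P(p)B^\alpha(p)z_\alpha+\cO_2.
\]
On the other hand, $\p_\alpha p=\Pi z_\alpha$ and $\p_\alpha w=z_\alpha-D\Psi(p)\Pi z_\alpha$. So \eqref{e:cancel} gives
\[
\p_\alpha\left(P(p)B^\alpha(p)w\right)=P(p)B^\alpha(p)z_\alpha+\left(D(PB^\alpha)(p)[\Pi z_\alpha]\right)w,
\]
and the last term is of class $\cO_2$. Hence $\Pi Z-\p_\alpha(PB^\alpha w)$ is a function of $(h,z)$ of class $\cO_2$. Furthermore, $PB^\alpha w$ is of class $\cO_1$ because $B^\alpha(0)=0$. The lemma follows with
\begin{gather*}
\cR_0=A^{-1/2}(1-\Pi)Z,\qquad\cR_\alpha=-D\Theta(h)\cN^\alpha-PB^\alpha w,\\
\cQ=\Pi Z-\p_\alpha(PB^\alpha w)-D^2\Theta(h)\left[z_\alpha,z_\alpha+\cN^\alpha\right].\qedhere
\end{gather*}
\end{proof}

A pointwise bound $\|\cQ\|\lesssim t^{-1}$ would lose a logarithm in Duhamel's formula. The next estimate prevents this loss.

\begin{proposition}[Localized Energy Estimate]\label{P:energy}
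If $\delta_0$ is small enough, then for all $x_0\in\R^k$ and $1\leq t\leq T$ we have, with $\eta=\eta_{x_0,t}$,
\[
\int_{\R^k}\eta\|u(t)\|^2\,dx+\int_1^t\!\!\int_{\R^k}\eta\|\cD u\|^2\,dx\,d\tau\lesssim\int_{\R^k}\eta\|u(1)\|^2\,dx.
\]
\end{proposition}

\begin{proof}
Pairing \eqref{e:u} at time $\tau$ with $\eta u$ and integrating by parts gives
\[
\frac12\frac{d}{d\tau}\int\eta\|u\|^2+\int\eta\|V\|^2=\int\eta\left(\langle\cR,V\rangle+\langle\cQ,u\rangle\right)+\int\p_\alpha\eta\,\langle\cR_\alpha-\p_\alpha u,u\rangle.
\]
We have $\|\cR\|\lesssim\delta_0\|V\|$, $\|\cQ\|\|u\|\lesssim\delta_0\|V\|^2$ and $|\p_x\eta|\leq t^{-1/2}\eta$. For small $\delta_0$, Young's inequality therefore yields
\[
\frac{d}{d\tau}\int\eta\|u\|^2+\int\eta\|V\|^2\leq\frac Ct\int\eta\|u\|^2.
\]
Gronwall's inequality on $[1,t]$ completes the proof.
\end{proof}

\subsection{Nonlinear Iteration}\label{S:iteration}

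We measure the solution by
\[
\zeta(T):=\|u\|_{C_0}+\|\cD u\|_{C_{1/2}},
\]
with the norms taken over $[1,T]$. This is finite and continuous in $T$, since $u$ and $\cD u$ are bounded with all their derivatives.

\begin{proposition}\label{P:iteration}
There is a constant $C_*$, independent of $T$, such that every solution satisfying \eqref{e:apriori} obeys
\[
\zeta(1)\leq C_*E_0,\qquad\zeta(T)\leq C_*\left(E_0+\zeta(T)^2\right).
\]
\end{proposition}

\begin{proof}
Lemma \ref{L:short}(ii) gives $\mu(u)\lesssim E_0$, which contains the first claim. We can write $\cR(Y)=\mathsf{a}(Y)V$, where $\mathsf{a}(Y)=\int_0^1D_V\cR(q,\theta V)\,d\theta$ is analytic and $\mathsf{a}(0)=0$. Consequently
\[
\|\cR(Y)\|_{C_{1/2}}\lesssim\|Y\|_{C_0}\|V\|_{C_{1/2}}\lesssim\zeta(T)^2,\qquad
\|\cQ(Y)\|_{L^\infty_1}\lesssim\|V\|_{L^\infty_{1/2}}^2\lesssim\zeta(T)^2.
\]
Since $\int\eta_{x_0,t}\,dx\lesssim t^{k/2}$, Proposition \ref{P:energy} gives
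\[
t^{-k/2}\int_1^t\!\!\int\eta_{x_0,t}\|\cQ(Y)\|\,dx\,d\tau\lesssim\sup_x\|u(x,1)\|^2\lesssim E_0^2\lesssim E_0.
\]
Now \eqref{e:sup} yields $\|u\|_{L^\infty_0}\lesssim E_0+\zeta(T)^2$. Inserting this into \eqref{e:schauder} with $\beta=0$ proves the second claim.
\end{proof}

Suppose that $4C_*^2E_0<1$. Then Proposition \ref{P:iteration} excludes the value $\zeta=2C_*E_0$ if $E_0>0$, and $h\equiv0$ if $E_0=0$. By continuity, $\zeta(T)\leq2C_*E_0$. With Lemma \ref{L:short}(ii) on $[0,1]$, this shows that \eqref{e:apriori} implies
\begin{equation}\label{e:improved}
|h|\leq C_{**}E_0\quad\text{on }M\times[0,T],
\end{equation}
where $C_{**}\geq1$ is independent of $T$.

We can now construct the global solution on $X$. Suppose that it has been defined up to an integer time $N\geq0$ and satisfies \eqref{e:improved} there. If $\eps$ is small, Lemma \ref{L:short} extends it to time $N+1$ with $|h|\leq CC_{**}E_0\leq\delta_0$. The extension is smooth across $t=N$ when $N\geq1$. It satisfies \eqref{e:apriori}, and hence \eqref{e:improved}, on $[0,N+1]$. By induction the solution exists for all time, the first bound in \eqref{e:main1} holds, and
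\begin{equation}\label{e:zeta}
\zeta(T)\lesssim E_0\qquad\text{for all }T\geq1.
\end{equation}

\subsection{Decay of the Modulation and of the Ricci Curvature}\label{S:decay}

The remaining assertions of Theorem \ref{T:main} require bounds on further derivatives of $Y$.

\begin{lemma}\label{L:derivatives}
If $\eps$ is small enough, then for $t\geq1$,
\[
\|V\|+\|\p_xY\|\lesssim E_0t^{-1/2},\qquad\|\p_xV\|+\|\p_x^2Y\|+\|\p_tY\|\lesssim E_0t^{-1}.
\]
\end{lemma}

\begin{proof}
By \eqref{e:zeta} and the definition of the classes $\cO_1$ and $\cO_2$,
\[
\|D_V\cR(Y)\|_{C_0}+\|D_q\cR(Y)\|_{C_{1/2}}+\|D_V\cQ(Y)\|_{L^\infty_{1/2}}+\|D_q\cQ(Y)\|_{L^\infty_1}\lesssim E_0.
\]
Let $v$ be one of $\p_\alpha u$, $\p_\alpha\p_{\alpha'}u$, $\p_tu$. Then $\mu(v)\lesssim E_0$ by Lemma \ref{L:short}(ii), and
\[
(\p_t+\cD^*\cD)v=\cD^*\left(D\cR(Y)[\Pi v,\cD v]+f\right)+D\cQ(Y)[\Pi v,\cD v]+e,
\]
where $f=e=0$ for the first order derivatives. We apply \eqref{e:schauder} on a finite time interval and absorb the terms that are linear in $v$. For $\beta\in\{0,\frac12\}$ this gives
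\begin{equation}\label{e:linearized}
\|\cD v\|_{C_{\beta+1/2}}\lesssim E_0+\|v\|_{L^\infty_\beta}+\|f\|_{C_{\beta+1/2}}+\|e\|_{L^\infty_{\beta+1}}.
\end{equation}

First take $v=\p_\alpha u$ and $\beta=\frac12$. By \eqref{e:zeta} we get $\|\p_xV\|_{C_1}\lesssim E_0$. As $\p_xq$ is a component of $V$, it follows that $\|\p_xY\|_{C_{1/2}}+\|\p_x^2q\|_{L^\infty_1}\lesssim E_0$.

Next take $v=\p_\alpha\p_{\alpha'}u$ and $\beta=\frac12$. Now $f=D^2\cR(Y)[\p_\alpha Y,\p_{\alpha'}Y]$, so $\|f\|_{C_1}\lesssim E_0^2$. In $e=D^2\cQ(Y)[\p_\alpha Y,\p_{\alpha'}Y]$, each term either contains $\p_xV$ or has the coefficient $D_q^2\cQ=O(\|V\|^2)$. So $\|e\|_{L^\infty_{3/2}}\lesssim E_0^2$. Since $\|v\|\lesssim\|\p_xV\|$, we obtain $\|\p_x^2V\|_{L^\infty_1}\lesssim E_0$.

Finally, projecting \eqref{e:u} onto $K$ gives
\begin{equation}\label{e:q}
\p_tq=\Delta_xq-\p_\alpha\Pi\cR_\alpha+\Pi\cQ,
\end{equation}
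and the bounds above show that $\|\p_tq\|_{L^\infty_1}\lesssim E_0$. Take $v=\p_tu$. Lemma \ref{L:short}(ii) gives $\|v\|_{L^\infty_0}\lesssim E_0$, so \eqref{e:linearized} with $\beta=0$ yields $\|\cD v\|_{L^\infty_{1/2}}\lesssim E_0$. The spectral gap of $A$ gives $\|v\|\lesssim\|\Pi v\|+\|A^{1/2}v\|$, and hence $\|v\|_{L^\infty_{1/2}}\lesssim E_0$. A second application of \eqref{e:linearized}, with $\beta=\frac12$, yields $\|\p_tV\|_{L^\infty_1}\lesssim E_0$.
\end{proof}

\begin{proof}[Completion of the proof of Theorem \ref{T:main}]
The function $p$ in \eqref{e:decomp} is analytic in $Y$ and vanishes at $Y=0$. So \eqref{e:main2} follows from \eqref{e:zeta} and Lemma \ref{L:derivatives}.

For $t\leq2$, the bound \eqref{e:main3} follows from Lemma \ref{L:short}(ii). For $t\geq2$, we use \eqref{e:main2} and $\|w\|\lesssim\|V\|$ to get
\[
|g-\hg_{p(x,t)}|\lesssim E_0t^{-1/2}\qquad\text{on }B_2(x)\times F\times[t-1,t].
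\]
Both $g$ and the fixed metric $\hg_{p(x,t)}$ solve \eqref{e:rdt} on this set, with bounded derivatives of all orders. Their difference solves a linear system with principal part $\Box$ and uniformly smooth coefficients. Interior estimates give \eqref{e:main3}.

It remains to bound $\Ric(g)=\frac12(\mathcal{L}_Wg-\p_tg)$. For $t\leq1$ this follows from Lemma \ref{L:short}(ii), so let $t\geq1$. Since $(h,\p_xh)$ is an analytic function of $Y$, Lemma \ref{L:derivatives} gives
\begin{equation}\label{e:gt}
\|\p_th\|_{H^{s+1}}+\|\p_x\p_th\|\lesssim E_0t^{-1},\qquad\|\p_xh\|\lesssim E_0t^{-1/2}.
\end{equation}
The restriction of $W$ to a fiber is also an analytic function of $Y$, with values in $H^s(F;\R^k\oplus TF)$. It vanishes on $\{V=0\}$ by Lemma \ref{L:equilibria}. Hence
\begin{equation}\label{e:W}
\|W\|\lesssim E_0t^{-1/2},\qquad\|\p_xW\|+\|\p_x^2W\|\lesssim E_0t^{-1}.
\end{equation}

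To improve the derivatives of $W$ along $F$, we apply the operator $\dv_g-\frac12d\tr_g$ to \eqref{e:rdt}. By the contracted Bianchi identity,
\[
\Delta_gW+\Ric(g)W=\left(\dv_g\p_tg-\tfrac12d\tr_g\p_tg\right)^\sharp.
\]
Fix $(x,t)$ and write $p=p(x,t)$. On the fiber over $x$, the right side is $O(E_0t^{-1})$ in $H^s$ by \eqref{e:gt}. By \eqref{e:main3} and \eqref{e:W}, replacing $g$ by $\hg_p$ on the left side causes an error $O(E_0^2t^{-1})$ in $H^{s-2}$. The $\R^k$ part of $\Delta_{\hg_p}W$ is $O(E_0t^{-1})$ by \eqref{e:W}. We conclude that
\[
\|\Delta_{\gamma_p}W\|_{H^{s-2}}\lesssim E_0t^{-1},
\]
where $\Delta_{\gamma_p}$ is the connection Laplacian of $\gamma_p$ on $\R^k\oplus TF$.

This operator annihilates the constant vectors in $\R^k$. It is an $O(|p|)$ perturbation of $\Delta_{g_F}$, whose kernel consists exactly of these vectors. By the elliptic estimate for $\Delta_{g_F}$, there is a $\overline W\in\R^k$ with $\|W-\overline W\|\lesssim E_0t^{-1}$. Together with \eqref{e:W} and Sobolev embedding, this gives $|\nabla W|+|W^i|\lesssim E_0t^{-1}$. Therefore
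\[
|\mathcal{L}_Wg|\lesssim|\nabla W|+|W^i\nabla_ih|+|W^\alpha\p_\alpha h|\lesssim E_0t^{-1}.
\]
With \eqref{e:gt}, this proves \eqref{e:main1}.
\end{proof}

\subsection{Convergence and Rigidity}\label{S:cor}

\begin{proof}[Proof of Corollary \ref{C:conv}]
(i) A finite cover of $X$ is a Riemannian product $(\R^k/\Lambda)\times F$, where $\Lambda$ is a lattice \cite{CG,FW}. Thus $u$ is $\Lambda$-periodic. Let $\bar q(t)$ be the mean of $q$ over $\R^k/\Lambda$. Since $\cD(u-\bar q)=V$, pairing \eqref{e:u} with $u-\bar q$ over $\R^k/\Lambda$ gives, as in Proposition \ref{P:energy},
\[
\frac{d}{dt}\int\|u-\bar q\|^2+\int\|V\|^2\leq0.
\]
The Poincar\'e inequality and the spectral gap of $A$ give $\int\|V\|^2\geq c\int\|u-\bar q\|^2$ with $c=c(X)>0$. Hence $\int\|u-\bar q\|^2$ and $\int_t^\infty\!\int\|V\|^2$ decay exponentially.

By \eqref{e:q}, $|\bar q'|$ is bounded by a multiple of the mean of $\|V\|^2$. So $\bar q$ converges exponentially to some $q_\infty\in K$. It follows that $h$ converges exponentially in $L^2$ to $\Theta^{-1}(q_\infty)=\Psi(q_\infty)$. Interpolation with Lemma \ref{L:short}(ii) gives exponential convergence in every $C^j$. The limit $\hg_{q_\infty}$ is Ricci-flat and descends to $X$.

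(ii) By \eqref{e:sub} and the maximum principle, for all $x_0$ and $R>0$ we have
\[
e^{-Ct}|h|^2\leq\sup_{B_R(x_0)\times F}|h(0)|^2+R^{-2}\left(|x-x_0|^2+Ct\right)\quad\text{on }B_R(x_0)\times F\times[0,1].
\]
Hence $h(1)\to0$ as $|x|\to\infty$, and by interpolation $\|u(x,1)\|\to0$ as well. Proposition \ref{P:energy} then implies
\[
\sup_{x_0}\,t^{-k/2}\int_{B_{\sqrt t}(x_0)}\|u(x,t)\|^2\,dx\longrightarrow0\qquad\text{as }t\to\infty.
\]
Because $\|\p_xu\|\lesssim t^{-1/2}$, the left side dominates a multiple of $\sup_x\|u(x,t)\|^{k+2}$. So $\|h(t)\|_{L^\infty}\to0$, and Lemma \ref{L:short}(ii) gives the same for all derivatives.
\end{proof}

The last two corollaries use a local maximum principle of the kind found in \cite{Ba16,LT}. We need it on sets $B_R\times F$ with $R$ arbitrarily large, and so we include a proof.

\begin{lemma}\label{L:barrier}
Let $g$ be a small solution on $[0,T]$ and let $m\in\{1,3\}$. Let $\varphi$ be continuous on $\overline{B_R(x_0)}\times F\times[0,T]$ and smooth for $t>0$. Suppose that $\Box\varphi\leq0$, $\varphi(\cdot,0)\leq0$ and $\varphi\leq\lambda t^{-m}$ for some $\lambda>0$. Then $\varphi\leq C\lambda R^{-2m}$ on $\{x_0\}\times F\times[0,T]$, where $C$ depends only on $k$.
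\end{lemma}

\begin{proof}
Take $x_0=0$ and put $\rho(x)=R^{-2}(R^2-|x|^2)^2$, so that $|\p_x\rho|^2\leq16\rho$ and $|\p_x^2\rho|\leq C$ on $B_R$. For a large constant $N$, consider
\[
b=\lambda N^m(\rho-Nt)^{-m}\qquad\text{on }\Omega=\{|x|<R,\ 0\leq t\leq T,\ 2Nt\leq\rho\}.
\]
On $\Omega$ we have $\rho-Nt\geq\rho/2$, and so
\[
\Box b\geq m\lambda N^m(\rho-Nt)^{-m-1}(N-C)>0.
\]
Where $2Nt=\rho$ we have $b=\lambda t^{-m}\geq\varphi$. Also $b>\varphi$ at $t=0$, and $b\to\infty$ as $|x|\to R$. By the maximum principle, $\varphi\leq b$ on $\Omega$. At $x=0$ this gives $\varphi\leq\lambda(2N)^mR^{-2m}$ for $2Nt\leq R^2$. For later times the same bound follows from $\varphi\leq\lambda t^{-m}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:liouville}]
Let $g(t)$ be the solution starting at $g_0$, which is smooth up to $t=0$. Lemma \ref{L:short}(ii) gives $|\Rm(g(t))|\lesssim1+E_0t^{-1}$. For small $\eps$, the evolution equation of the Ricci tensor therefore implies
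\[
\Box|\Ric|_g^2\leq c_n|\Rm|_g|\Ric|_g^2\leq(C+t^{-1})|\Ric|_g^2.
\]
Thus $\varphi=t^{-1}e^{-Ct}|\Ric|_g^2$ satisfies $\Box\varphi\leq0$, and $\varphi\lesssim t^{-3}$ by \eqref{e:main1}. Since $\Ric(g_0)=0$, it extends continuously by $0$ to $t=0$. Letting $R\to\infty$ in Lemma \ref{L:barrier} shows that $\Ric(g(t))=0$ for all $t$.

It follows that $\p_tg=\mathcal{L}_Wg$. As $|W|\lesssim t^{-1/2}$, the flow of $-W$ exists for all time and gives isometries $\phi_t:(M,g_0)\to(M,g(t))$. Fix $o\in M$ and compose $\phi_t$ with a translation of $\R^k$ that moves $\phi_t(o)$ into $\{0\}\times F$. By \eqref{e:main2} and \eqref{e:main3}, the translated metrics converge locally smoothly to some $\hg_p$ along a sequence $t_j\to\infty$. The corresponding isometries are uniformly bi-Lipschitz with respect to $\hg$. A subsequence converges to a distance preserving bijection $(M,g_0)\to(M,\hg_p)$, which is smooth by the Myers--Steenrod theorem.
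\end{proof}

\begin{proof}[Proof of Corollary \ref{C:scal}]
We may assume that $\kappa:=\inf\Sc(g_0)>0$, so that $E_0>0$. Let $\chi$ be a cutoff supported in $B_R$, with $0\leq\chi\leq1$ and $\chi=1$ near $\overline{B_{R/2}}$. Let $g(t)$ be the solution on $M$ starting at $\hg+\chi(g_0-\hg)$. By \eqref{e:main1}, $|\Sc(g(t))|\leq\lambda/t$ with $\lambda=CE_0$.

Put $T=2\lambda/\kappa$ and $\varphi=\kappa-\Sc(g)$. Then $\Box\varphi=-2|\Ric|_g^2\leq0$. Moreover $\varphi(\cdot,0)\leq0$ on $\overline{B_{R/2}}\times F$, and $\varphi\leq3\lambda/t$ for $t\leq T$. Since $\varphi(\cdot,T)\geq\kappa/2$, Lemma \ref{L:barrier} with $m=1$ gives $\kappa\lesssim\lambda R^{-2}$.
\end{proof}

\appendix
\section{Bounds on Singular Integrals}

Proposition \ref{P:linear} uses an operator valued form of the classical Schauder estimate. What matters is that its constant is independent of the scale $R$. For one of the four kernels in \eqref{e:four}, we write
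\[
(\cK*f)(x,t)=\int_0^\infty\!\!\int_{\R^k}\cK(\xi,\sigma)f(x-\xi,t-\sigma)\,d\xi\,d\sigma.
\]
When $m=2$, this integral is improper at $\sigma=0$.

\begin{lemma}\label{L:singular}
Let $R>0$, and let $f$ be a bounded H\"older continuous function on $\R^k\times(-\infty,t_0]$ that vanishes for $t\leq t_0-R^2$. Put $N(f)=\sup\|f\|+R^{1/2}[f]$. Then, with constants independent of $R$,
\[
N(\cK*f)\lesssim R^{2-m}\sup\|f\|\quad\text{if }m=0,1,\qquad N(\cK*f)\lesssim N(f)\quad\text{if }m=2.
\]
\end{lemma}

\begin{proof}
Parabolic rescaling replaces $A$ by $R^2A$, and the constant in \eqref{e:kernel} is the same for every nonnegative self-adjoint operator. So we may assume that $R=1$.

Let $0\leq\theta\leq1$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. By the support condition, we may replace $\cK$ by $\theta(\sigma)\cK$. In particular, the case $m=0$ reduces to the bounds for $m=1$. For $0<r\leq1$ we split the kernel into
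\[
\cK'=\theta(\sigma/r^2)\cK,\qquad\cK''=\left(\theta(\sigma)-\theta(\sigma/r^2)\right)\cK.
\]
Note that $\cK''$ satisfies \eqref{e:kernel}, is supported in $r^2\leq\sigma\leq2$, and vanishes when $r=1$. We bound the oscillation of $\cK*f$ between two points at parabolic distance $r$. Distances larger than $1$ are covered by the bound on the supremum.

Let $m=1$. Then $\|\cK'*f\|\lesssim r\sup\|f\|$, and the choice $r=1$ bounds the supremum of $\cK*f$. By the mean value theorem, the oscillation of $\cK''*f$ is at most a multiple of
\[
\sup\|f\|\int_{r^2}^2\left(r\sigma^{-1}+r^2\sigma^{-3/2}\right)d\sigma\lesssim r^{1/2}\sup\|f\|.
\]

Let $m=2$. Every entry of $\cK$ except the first contains a derivative of $G_\sigma$, so
\[
\int_{\R^k}\cK(\xi,\sigma)\,d\xi=\operatorname{diag}\left(Ae^{-\sigma A},0,\dots,0\right).
\]
By the spectral theorem, $U_r:=\int_0^\infty\!\int\cK'\,d\xi\,d\sigma$ converges strongly and has norm at most $1$. Subtracting the value of $f$ at the base point, we get
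\[
\|\cK'*f-U_rf\|\lesssim[f]\int_0^{2r^2}\sigma^{-3/4}\,d\sigma\lesssim r^{1/2}[f].
\]
This bounds the oscillation of $\cK'*f$ by a multiple of $r^{1/2}[f]$. With $r=1$, it also bounds the supremum of $\cK*f$ by a multiple of $N(f)$. The derivatives of $\cK''$ have integral zero, so the same subtraction gives
\[
\|\p_x(\cK''*f)\|\lesssim[f]\int_{r^2}^\infty\sigma^{-5/4}\,d\sigma\lesssim r^{-1/2}[f],\qquad
\|\p_t(\cK''*f)\|\lesssim[f]\int_{r^2}^\infty\sigma^{-7/4}\,d\sigma\lesssim r^{-3/2}[f].
\]
Hence the oscillation of $\cK''*f$ is also at most a multiple of $r^{1/2}[f]$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AKWW} B.~Ammann, K.~Kr\"oncke, H.~Weiss, and F.~Witt. Holonomy rigidity for Ricci-flat metrics. {\em Math. Z.}, 291:303--311, 2019.

\bibitem{Ba14} R.~H. Bamler. Stability of hyperbolic manifolds with cusps under Ricci flow. {\em Adv. Math.}, 263:412--467, 2014.

\bibitem{Ba16} R.~H. Bamler. A Ricci flow proof of a result by Gromov on lower bounds for scalar curvature. {\em Math. Res. Lett.}, 23:325--337, 2016.

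\bibitem{CG} J.~Cheeger and D.~Gromoll. The splitting theorem for manifolds of nonnegative Ricci curvature. {\em J. Differential Geom.}, 6:119--128, 1971.

\bibitem{DWW} X.~Dai, X.~Wang, and G.~Wei. On the stability of Riemannian manifold with parallel spinors. {\em Invent. Math.}, 161:151--176, 2005.

\bibitem{dR} B.~de~Rijk. Nonlinear stability and asymptotic behavior of periodic wave trains in reaction-diffusion systems against $C_{\rm ub}$-perturbations. arXiv:2205.04272.

\bibitem{dRvW} B.~de~Rijk and J.~van Winden. Stability and dynamics of planar fronts in reaction-diffusion systems under nonlocalized perturbations. arXiv:2601.05832.

\bibitem{DK} A.~Deruelle and K.~Kr\"oncke. Stability of ALE Ricci-flat manifolds under Ricci flow. {\em J. Geom. Anal.}, 31:2829--2870, 2021.

\bibitem{DO} A.~Deruelle and T.~Ozuch. Dynamical (in)stability of Ricci-flat ALE metrics along Ricci flow. arXiv:2104.10630.

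\bibitem{FW} A.~E. Fischer and J.~A. Wolf. The structure of compact Ricci-flat Riemannian manifolds. {\em J. Differential Geom.}, 10:277--288, 1975.

\bibitem{GIK} C.~Guenther, J.~Isenberg, and D.~Knopf. Stability of the Ricci flow at Ricci-flat metrics. {\em Comm. Anal. Geom.}, 10:741--777, 2002.

\bibitem{HHS} S.~Hall, R.~Haslhofer, and M.~Siepmann. The stability inequality for Ricci-flat cones. {\em J. Geom. Anal.}, 24:472--494, 2014.

\bibitem{Has} R.~Haslhofer. Perelman's lambda-functional and the stability of Ricci-flat metrics. {\em Calc. Var. Partial Differential Equations}, 45:481--504, 2012.

\bibitem{HM} R.~Haslhofer and R.~M\"uller. Dynamical stability and instability of Ricci-flat metrics. {\em Math. Ann.}, 360:547--553, 2014.

\bibitem{Hein} H.-J. Hein. A Liouville theorem for the complex Monge--Amp\`ere equation on product manifolds. {\em Comm. Pure Appl. Math.}, 72:122--135, 2019.

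\bibitem{JP} M.~A. Johnson and W.~R. Perkins. Subharmonic dynamics of wave trains in reaction-diffusion systems. {\em Phys. D}, 422:132891, 2021.

\bibitem{JZ} M.~A. Johnson and K.~Zumbrun. Nonlinear stability of spatially-periodic traveling-wave solutions of systems of reaction-diffusion equations. {\em Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 28:471--483, 2011.

\bibitem{KO} D.~Kim and T.~Ozuch. Ricci flow on ALF manifolds. arXiv:2510.21997.

\bibitem{KL} H.~Koch and T.~Lamm. Geometric flows with rough initial data. {\em Asian J. Math.}, 16:209--235, 2012.

\bibitem{KP} K.~Kr\"oncke and O.~Petersen. Convergence of the Ricci flow to Ricci-flat ALE manifolds and positive scalar curvature rigidity. arXiv:2009.11854.

\bibitem{Lee} M.-C. Lee. Quantification of scalar curvature under $C^0$ convergence using smoothing. arXiv:2604.17759.

\bibitem{LT} M.-C. Lee and L.-F. Tam. Some local maximum principles along Ricci flows. {\em Canad. J. Math.}, 74:329--348, 2022.

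\bibitem{MY} L.~Mazurowski and X.~Yao. Quantification of $C^0$ convergence in dimension three. arXiv:2604.14087.

\bibitem{SSS} O.~C. Schn\"urer, F.~Schulze, and M.~Simon. Stability of Euclidean space under Ricci flow. {\em Comm. Anal. Geom.}, 16:127--158, 2008.

\bibitem{Ses} N.~\v{S}e\v{s}um. Linear and dynamical stability of Ricci-flat metrics. {\em Duke Math. J.}, 133:1--26, 2006.

\bibitem{Shi} W.-X. Shi. Deforming the metric on complete Riemannian manifolds. {\em J. Differential Geom.}, 30:223--301, 1989.

\bibitem{Sim} M.~Simon. Deformation of $C^0$ Riemannian metrics in the direction of their Ricci curvature. {\em Comm. Anal. Geom.}, 10:1033--1074, 2002.

\bibitem{SW} M.~Stolarski and A.~Waldron. Integrable deformations and stability of the Ricci flow. arXiv:2604.15198.

\bibitem{Wang} M.~Y. Wang. Preserving parallel spinors under metric deformations. {\em Indiana Univ. Math. J.}, 40:815--844, 1991.

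\end{thebibliography}
\end{document}
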